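\documentclass[11pt,a4paper]{article}

\usepackage{amsmath,amsthm,amsfonts}
\usepackage{cite}
\usepackage{mathptmx,times}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\Sine}{\mathrm{Sine}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{\bf Remark}

\begin{document}

\title{\bf Random matrix statistics in the spectra\\ of quantum graphs}
\author{Claude}
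\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the high-energy spectrum of magnetic Schr\"odinger operators with
Kirchhoff conditions on finite graphs with incommensurate edges. We construct a
sequence of graphs for which, for almost every choice of the edge lengths, the
local statistics of the eigenvalues converge to those of the Gaussian orthogonal
ensemble. With suitable magnetic fluxes the limit is that of the Gaussian
unitary ensemble. This proves, for a particular family of graphs, the random
matrix behaviour predicted by Kottos and Smilansky. The spectral problem is
reduced to a matrix Weyl function with Poisson poles and Gaussian residues, and
the zeros of its determinant are shown to approach the sine process.
\end{abstract}

\section{Introduction}

A quantum graph is a network of intervals carrying a Schr\"odinger operator.
Its spectrum is encoded in matrices of finite size, and this has made it a
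standard model both of periodic media and of quantum chaos; see the
monograph~\cite{BK} and the survey~\cite{BG}. The structure of the spectrum
depends strongly on the arithmetic of the edge lengths.

For identical edges the problem is combinatorial. Pankrashkin~\cite{P} computed
the Weyl function of the vertices and deduced that, away from the Dirichlet
eigenvalues of an edge, the spectrum is obtained from that of the discrete
magnetic Laplacian by inverting the Hill discriminant. On a finite graph the same
finite pattern is then repeated in every band of the Hill operator, and questions
on its statistics are questions on adjacency matrices, cf.~\cite{BHKY}.

For incommensurate edges no such separation takes place. Kottos and
Smilansky~\cite{KS} found numerically that the eigenvalues of a large well
connected graph are then distributed like those of the Gaussian orthogonal
ensemble (GOE), or of the Gaussian unitary ensemble (GUE) in a magnetic field.
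This is the form taken on graphs by the conjecture of Bohigas, Giannoni and
Schmit~\cite{BGS}. It is supported by periodic orbit expansions~\cite{BSW} and by
supersymmetric calculations~\cite{GA,PW}, and a criterion for its validity was
proposed in~\cite{T}. On the rigorous side, the average over the energy can be
replaced by an average over independent phases on the edges~\cite{BaGa,BW}, and
random matrix statistics are known to appear if the scattering matrix of the
graph is replaced by a Haar distributed one, see~\cite{AV}. Star graphs have
different statistics~\cite{BBK}. We know of no sequence of graphs with Kirchhoff
conditions and incommensurate edges for which the prediction has been proved.

In this paper we give such a sequence. We take many copies of a regular graph
of large girth and join all their vertices to $N$ additional vertices. The edge
lengths are drawn independently from any continuous distribution on a compact
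subinterval of $(0,\infty)$, and are then frozen. We show that the unfolded
spectrum of the resulting operator, seen from a typical high energy, converges in
law to the bulk point process of the GOE as the parameters grow. Putting the flux
$\pi/2$ on some of the edges turns the limit into that of the GUE (see
theorem~\ref{thmain} in section~\ref{sec-main}). In particular, the level
spacings follow the Gaudin--Mehta laws. The result concerns this family only. It
does not settle the conjecture for complete graphs or for random regular graphs.

The difficulty is that the only randomness available consists of one phase per
edge, so that there is no Gaussian component to exploit. We create one in two
steps. First, the eigenfunctions of a graph of large girth and large degree are
spread over many edges. The mechanism is the resonant delocalization of Aizenman
and Warzel~\cite{AW1}, which in our setting has a short proof. The residues of the
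Weyl function of the $N$ additional vertices therefore obey a central limit
theorem. Second, each of these vertices acts on the spectrum by a random
interlacing step. This is the Markov chain studied by Najnudel and
Vir\'ag~\cite{NV}, who proved that it preserves the sine process. We show that
the chain converges to the sine process when started from Poisson points. Here we
use the mean value property of stationary Herglotz functions~\cite{AW2} and a
coupling modelled on the one introduced in~\cite{BEYY} for Dyson Brownian motion.
A related universality theorem for sums of randomly rotated matrices is due to
Che and Landon~\cite{CL}.

\section{Schr\"odinger operators on graphs with incommensurate edges}\label{sec-set}

Let $\Gamma$ be a finite oriented graph without self-loops; multiple edges are
allowed. An edge $e$ is identified with $[0,\ell_e]$ and carries a flux
$\varphi_e\in\RR$ and a real bounded potential $U_e$. The operator $H$ acts by
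$(f_e)\mapsto(-f_e''+U_ef_e)$. At each vertex $v$ we impose the Kirchhoff
conditions: the values $f_e(0)$ on the outgoing edges and
$e^{i\varphi_e}f_e(\ell_e)$ on the incoming edges are equal to a common number
$f(v)$, and
\[
\sum_{e\text{ outgoing}}f_e'(0)-\sum_{e\text{ incoming}}e^{i\varphi_e}f'_e(\ell_e)=0 .
\]
In auxiliary graphs some vertices will carry the Dirichlet condition instead.

Let $k_j^2$ be the positive eigenvalues of $H$ and let $\cL=\sum_e\ell_e$. The
unfolded eigenvalues $\xi_j=\cL k_j/\pi$ have mean density one. Choose $t$
uniformly in $[0,K]$. The limit in law of the configuration $\{\xi_j-t\}$ as
$K\to\infty$ is called the \emph{spectral process} of $\Gamma$ and is denoted by
$\Xi_\Gamma$. Configurations are counted with multiplicity and carry the vague
topology, and $\dist$ is a bounded metric for the weak convergence of their laws.
We write $\Sine_1$ and $\Sine_2$ for the bulk limits of the GOE and the GUE with
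density one. Throughout, $\beta\in\{1,2\}$ is fixed, and $\FF=\RR$ for $\beta=1$,
$\FF=\CC$ for $\beta=2$.

Assign a phase $\theta_e$ to each edge. Let $\sA(\theta)$ be the matrix, indexed
by the Kirchhoff vertices, obtained by adding up the blocks
\begin{equation}\label{eq-block}
\frac1{\sin\theta_e}\begin{pmatrix}-\cos\theta_e&e^{-i\varphi_e}\\ e^{i\varphi_e}&-\cos\theta_e\end{pmatrix}
\end{equation}
placed at the initial and terminal vertices of the edges. Put
$\zeta(\theta)=\det\sA(\theta)\prod_e\sin\theta_e$. For real $\theta$, let
$\cK(\theta)$ be the space of solutions of $-f''=f$ satisfying the vertex
conditions on the graph with lengths $\theta_e$; it depends on $\theta$ modulo
$2\pi$. We use the following standard facts~\cite{KS,BK}. Up to a nonzero
constant,
\[
\zeta(\theta)=e^{-i\sum\theta_e}\det(1-e^{i\Theta}S),
\]
where $S$ is a constant unitary matrix indexed by the directed edges and $\Theta$
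is the diagonal matrix of the phases. The space $\cK(\theta)$ is isomorphic to
$\ker(1-e^{i\Theta}S)$. For real $\theta$ the zeros of
$z\mapsto\zeta(\theta+z\ell)$ are real and have the orders
$\dim\cK(\theta+z\ell)$. For $U=0$ the $k_j$ are the positive zeros of
$\zeta(k\ell)$. The next lemma is the reduction of Barra and Gaspard~\cite{BaGa}.

\begin{lemma}\label{lem-torus}
If the lengths are rationally independent, then $\Xi_\Gamma$ exists and does not
depend on $U$. It is distributed as the set of zeros of
$z\mapsto\zeta(\theta+\pi z\ell/\cL)$, where the $\theta_e$ are independent and
uniform on $[0,2\pi)$.
\end{lemma}

\begin{proof}
By the min-max principle, $U$ changes $k_j$ by $O(1/k_j)$, so we may take $U=0$.
The set of zeros depends continuously on $\theta$ by the Hurwitz theorem, and the
line $t\mapsto\pi t\ell/\cL$ is equidistributed on the torus.
\end{proof}

We now define our graphs. Let $N,n\ge1$, let $G$ be a finite simple $d$-regular
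graph with vertex set $V$, and put
\[
r=2\big\lceil d\sqrt{\log d}\,\big\rceil,\qquad p=rN .
\]
The graph $\Gamma(N,G,n)$ consists of $n$ disjoint copies of $G$ and $N$ further
vertices, the \emph{hubs}. Every vertex of every copy is joined to every hub by
$r$ edges, the \emph{spokes}, oriented towards the hub. For $\beta=1$ all fluxes
vanish. For $\beta=2$ half of the spokes in each bundle of $r$ have the flux
$\pi/2$, and all other fluxes vanish. The lengths are independent, with a common
non-atomic distribution supported by a compact subinterval of $(0,\infty)$ and
with mean $\bar\ell$. They are rationally independent almost surely.

\section{Herglotz matrices and their zeros}\label{sec-herg}

By a \emph{Herglotz matrix} we mean a meromorphic matrix function $M$ with
$M(\bar z)=M(z)^*$ and $\im M(z)>0$ for $\im z>0$. Suppose that the poles of $M$
lie in a configuration $P\subset\RR$ and that each point of $P$ contributes a
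residue of rank at most one. Denote by $Z(P,M)$ the configuration obtained from
$P$ by adding the zeros and removing the poles of $\det M$. Locally this is the set
of zeros of the holomorphic function $\det M(z)\prod_{x\in P}(x-z)$, where only
the nearby points $x$ are retained. Let $n_-$ denote the number of negative
eigenvalues. A continuous branch of $\arg\det M$ in the upper half-plane has the
boundary values $\pi n_-(M(E))$. Hence, for $f\in C^1_c(\RR)$,
\begin{equation}\label{eq-count}
\sum_{y\in Z(P,M)}f(y)-\sum_{x\in P}f(x)=\int f'(E)\,n_-\big(M(E)\big)\,dE .
\end{equation}

A random function of $z$ is \emph{stationary} if its law is invariant under real
translations. The following observation, cf.~\cite{AW2}, will be used repeatedly.

\begin{lemma}\label{lem-mean}
Let $u$ be a stationary random harmonic function in the upper half-plane, bounded
by a non-random constant in each half-plane $\im z\ge\eta>0$. If $u(i\eta)\to c$
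in probability as $\eta\to\infty$, with $c$ non-random, then $\EE u(z)=c$.
\end{lemma}

\begin{proof}
The function $\EE u$ is harmonic and depends on $\im z$ only. It is therefore
affine in $\im z$, and it tends to $c$ at infinity.
\end{proof}

Let $M$ be a stationary $k\times k$ Herglotz matrix with $M(i\eta)\to ia$ in
probability, $a>0$. Taking $u=-\im\tr(M+i\delta)^{-1}$ and passing to the real
axis, we obtain
\begin{equation}\label{eq-weg}
\EE\tr\frac{\delta}{M(E)^2+\delta^2}=\frac k{a+\delta},\qquad E\in\RR,\ \delta>0 .
\end{equation}

Below $\|\cdot\|$ is the Euclidean or Hilbert--Schmidt norm. Let $\nu$ be a
probability measure on $\FF^N$ with $\int yy^*d\nu=1$ and a finite fourth moment.
Let $P$ be a Poisson process on $\RR$ of intensity one, with independent marks
$y_x$ of law $\nu$. Put
\[
M_\nu(z)=\lim_{R\to\infty}\sum_{x\in P,\,|x|\le R}\frac{y_xy_x^*}{x-z},\qquad X_\nu=Z(P,M_\nu).
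\]
The limit exists almost surely and is a stationary Herglotz matrix. By Campbell's
formula,
\begin{equation}\label{eq-camp}
\EE M_\nu(i\eta)=i\pi,\qquad \EE\|M_\nu(i\eta)-i\pi\|^2=\frac\pi\eta\int\|y\|^4d\nu .
\end{equation}
If $\nu$ is the standard Gaussian measure on $\FF^N$, we write $M_N$, $X_N$ and
$g_x$ for $M_\nu$, $X_\nu$ and $y_x$.

\begin{lemma}\label{lem-cont}
Let $P^{(n)}$ be marked point processes and let $M^{(n)}$ be random Herglotz
matrices with
\[
M^{(n)}(z)-M^{(n)}(w)=\sum_{x\in P^{(n)}}y_xy_x^*\Big(\frac1{x-z}-\frac1{x-w}\Big).
\]
Assume that, with some constant $C$,
\begin{itemize}
\item[\textup{(i)}] on each bounded interval, $P^{(n)}$ converges in law to the
Poisson process with marks of law $\nu$;
\item[\textup{(ii)}] $\EE\sum_{x\in P^{(n)}\cap I}\|y_x\|^2\le C|I|$ for all intervals $I$;
\item[\textup{(iii)}] $\limsup_n\EE\|M^{(n)}(i\eta)-i\pi\|^2\le C/\eta$ for all $\eta\ge1$.
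\end{itemize}
Then $Z(P^{(n)},M^{(n)})\to X_\nu$ in law.
\end{lemma}

\begin{proof}
Fix a disc and write
\[
M^{(n)}(z)=i\pi+\sum_{|x|\le R}y_xy_x^*\Big(\frac1{x-z}-\frac1{x-i\eta}\Big)+e_n(z).
\]
For large $R$ the remainder $e_n$ is holomorphic in the disc. By (ii) and (iii),
$\limsup_n\EE\sup\|e_n\|\le C\eta^{-1/2}+C(\eta)/R$. The same bound holds for
$M_\nu$, and the finite sums converge in law by (i). So the marked poles and the
regular parts converge jointly in law. Since $\det M_\nu\not\equiv0$, the Hurwitz
theorem gives the assertion.
\end{proof}

Consider $M_{N+T}$, whose upper left block is $M_N$. Let $\hat M$ be the Schur
complement of this block, and let $\hat M_k$ be the upper left $k\times k$ block
of $\hat M$. These are stationary Herglotz matrices tending to $i\pi$ in
probability at $i\infty$.

\begin{lemma}\label{lem-schur}
The process $X_N$ is simple and stationary and has intensity one. One has
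$X_{N+k}=Z(X_N,\hat M_k)$ for $k\le T$, and
\begin{equation}\label{eq-hat}
\hat M(z)=i\pi+\lim_{\rho\to\infty}\sum_{y\in X_N}h_yh_y^*\Big(\frac1{y-z}-\frac1{y-i\rho}\Big)
\end{equation}
in probability. Given $X_N$, the $h_y$ are independent standard Gaussian vectors
in $\FF^T$.
\end{lemma}

\begin{proof}
By \eqref{eq-count}, the numbers of points of $X_N$ and $P$ in an interval differ
by at most $N$. This gives the intensity and the finiteness of all local moments.
The formula for $X_{N+k}$ follows from $\det M_{N+k}=\det M_N\det\hat M_k$.

Split the marks as $(g_x,g_x')\in\FF^N\times\FF^T$. If the term of $x\in P$ is
removed from $M_N$, the value of the rest at $x$ is independent of $g_x$ and is
distributed as $M_N(0)$, which is almost surely invertible. Hence, almost surely,
$\det M_N$ has a simple pole at each $x\in P$. The entries of $\hat M$ are
quotients of minors of $M_{N+T}$ by $\det M_N$, so $\hat M$ is regular there.

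Suppose that $X_N$ is simple. For $y\in X_N$ choose $f_y\in\ker M_N(y)$ with
$f_y^*M_N'(y)f_y=1$. Then $M_N(z)^{-1}=f_yf_y^*/(z-y)+O(1)$, so
$\hat M(z)=h_yh_y^*/(y-z)+O(1)$ with
\[
h_y=\sum_{x\in P}g_x'\,\psi_y(x),\qquad \psi_y(x)=\frac{g_x^*f_y}{x-y}.
\]
The $\psi_y$ are orthonormal in $l^2(P)$: they are normalized, and for $y\ne y'$
their scalar product is $f_y^*\big(M_N(y)-M_N(y')\big)f_{y'}/(y-y')=0$. They do
not depend on the $g'_x$, so the $h_y$ have the stated law. Formula \eqref{eq-hat}
is the Herglotz representation of $\hat M$. Finally, the zeros of the scalar
function $\hat M_1$ are simple, so the simplicity of $X_N$ follows by induction
from $X_0=P$.
\end{proof}

\section{Cells and their Dirichlet-to-Neumann maps}\label{sec-cell}

A \emph{cell} is one copy of $G$ with its spokes and with the Dirichlet condition
at their hub ends. Let $\cE$ be its edge set and $\cS\subset\cE$ the set of
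spokes, so that $|\cE|=|V|(p+d/2)$. The fluxes of a cell can be gauged away, and
we take its eigenfunctions real.

For $f\in\cK(\theta)$ the quantity $Q_e(f)=|f_e|^2+|f'_e|^2$ is constant along
$e$. It is the derivative in $\theta_e$ of the quadratic form of the block
\eqref{eq-block} at the boundary values of $f$. Let
$\Sigma=\{\theta:\cK(\theta)\ne0\}$. Differentiating the equation
$e^{i\Theta}Sa=a$ along a smooth family of solutions gives
\begin{equation}\label{eq-var}
\sum_e\dot\theta_e\,Q_e(f)=0 .
\end{equation}

The algebraic set where $\dim\cK\ge2$ has codimension at least two,
cf.~\cite{Fr,CdV}. Indeed, otherwise it contains a piece of a hypersurface on
which $\dim\cK$ is constant. By \eqref{eq-var}, each form $Q_e$ on $\cK(\theta)$
is then a multiple of the positive definite form $\sum_eQ_e$. On a spoke $Q_e$ has
rank at most one, so it vanishes. Thus all $f\in\cK(\theta)$ vanish at all
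vertices. But then every $Q_e$ has rank at most one and vanishes, a contradiction.

At the other points of $\Sigma$ we normalize $f$ by $\sum_eQ_e=1$ and give it a
random overall sign. For $e\in\cS$ let $A_e$ be the derivative of $f$ at the hub
end, so that $A_e^2=Q_e$. By \eqref{eq-var} the vector $(Q_e)$ is normal to
$\Sigma$. Let $\mathbf P$ be the normalized flux of the vector $(1,\dots,1)$
through $\Sigma$, with expectation $\mathbf E$. For uniform $\theta$ and a vector
$\ell$ with non-negative entries, the transversal crossings of $\Sigma$ by the
line $\theta+k\ell$ have the intensity
\begin{equation}\label{eq-flux}
\frac{|\cE|}{\pi}\,\Lambda\,dk\,d\mathbf P,\qquad \Lambda=\sum_e\ell_eQ_e .
\end{equation}
The constant is fixed by the case $\ell=(1,\dots,1)$, in which there are $2|\cE|$
crossings per period $2\pi$.

\begin{lemma}\label{lem-spread}
For $e\in\cS$ one has $\mathbf EA_e^2=1/|\cE|$. If $N$ is fixed and
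$d\ge d_0(N)$, then $\mathbf E\sum_{e\in\cS}A_e^4\to0$ as the girth of $G$ tends
to infinity.
\end{lemma}

\begin{proof}
Let $e$ be a spoke at a vertex $v$. Remove $e$, add $z$ to all remaining phases,
and put $m(z)=1/(\sA^{-1})_{vv}$. For almost all values of the remaining phases,
the points of $\Sigma$ with $A_e\ne0$ are the two solutions $\theta_e$ of
$\cot\theta_e=m(0)$. For the solution with $f(v)=1$ one has $Q_e=1+m(0)^2$, while
the other $Q_{e'}$ add up to $m'(0)$. We apply \eqref{eq-flux} with $\ell$ equal to
the unit vector of $e$. This gives $\mathbf EA_e^2=1/|\cE|$ and
\[
|\cE|\,\mathbf EA_e^4=\EE\,\frac{1+m(0)^2}{1+m(0)^2+m'(0)},
\]
where on the right the remaining phases are independent and uniform. By
\eqref{eq-weg} with $a=d+p-1$, the variables $m(0)$ are tight, uniformly in $G$.
It remains to show that $m'(0)\to\infty$ in probability.

The Herglotz representation gives $m'(0)\ge\im m(i\eta)/\eta$. For $z=i\eta$ the
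matrix $\sA$ is bounded, has nearest neighbour entries only, and satisfies
$\im\sA\ge\tanh(\eta/2)$. Its inverse is therefore a Neumann series in
$1+i\epsilon\sA$, converging uniformly in $G$ for small $\epsilon>0$. So, as the
girth grows, $m(i\eta)$ converges in law to the same quantity for the infinite
$d$-regular tree with spokes. It suffices to prove that on the tree
$\im m(i\eta)/\eta\to\infty$ almost surely as $\eta\downarrow0$.

Orient the tree away from $v$. For an edge $b$ of the tree, let $s_b$ be the Weyl
function of the subtree beyond $b$ at its root. Let $m_b$ be the Weyl function of
this subtree together with $b$, at the initial point of $b$. Then $m$ is the sum of
$d$ functions $m_b$ and $p-1$ terms $-\cot(\theta_{e'}+z)$. Taking Schur
complements gives
\begin{equation}\label{eq-rec}
\frac{1+im_b}{1-im_b}=e^{2i(\theta_b+z)}\,\frac{1+is_b}{1-is_b},\qquad
s_b=\sum_{b'}m_{b'}-\sum_{e'}\cot(\theta_{e'}+z).
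\end{equation}
The sums run over the $d-1$ successors $b'$ of $b$ and the $p$ spokes at the end
of $b$. By stationarity all these functions almost surely have finite boundary
values at $z=0$, which we denote by the same letters. Put
\[
\tau_b=\lim_{\eta\downarrow0}\frac{\im m_b(i\eta)}{\eta\,|m_b(i\eta)+i|^2}\in[0,\infty].
\]
The limit exists because $\im m_b(i\eta)/\eta$ is monotone. From \eqref{eq-rec},
\begin{equation}\label{eq-tau}
\tau_b=1+\sum_{b'}W_{b'}\tau_{b'}+\frac{\sum_{e'}\sin^{-2}\theta_{e'}}{|s_b+i|^2},
\qquad W_{b'}=\frac{|m_{b'}+i|^2}{|s_b+i|^2}.
\end{equation}
Thus $\tau_b$ is finite if and only if all the independent copies $\tau_{b'}$ are
finite. Hence $\PP(\tau_b<\infty)$ is $0$ or $1$.

Suppose that it is $1$. Then all boundary values are real, and
$m_b=\tan(\theta_b+\arctan s_b)$. Given all phases except $\theta_b$, this is a
standard Cauchy variable. Among the variables $m_{b'}$, only $m_b$ and those of the
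predecessors of $b$ depend on $\theta_b$. Therefore the $m_b$ and the
$\cot\theta_{e'}$ form an independent family of standard Cauchy variables. In
particular, the edges with $W_b\ge1$ form a Galton--Watson tree. Put
$\kappa=p+d-2$ and let $c,c'$ be independent standard Cauchy variables. Then
\[
\PP(W_b\ge1)=\PP\big(|c+\kappa c'|\le|c|\big)
\ge\int_1^{\kappa/2}\frac{2}{\pi(1+t^2)}\cdot\frac{2t}{\kappa}\cdot\frac1{2\pi}\,dt
\ge\frac{\log(\kappa/2)}{\pi^2\kappa}.
\]
Since $\kappa\sim2Nd\sqrt{\log d}$, the mean offspring $(d-1)\PP(W_b\ge1)$ exceeds
one for large $d$. With positive probability there is then an infinite path on
which $W\ge1$, and \eqref{eq-tau} gives $\tau_b=\infty$. This contradiction shows
that $\tau_b=\infty$ almost surely.
\end{proof}

Let $\cS_a$ be the set of spokes of the cell leading to the hub $a$. Define
$y,Y\in\FF^N$ and a probability measure $\nu_G$ by
\[
y_a=\sum_{e\in\cS_a}e^{i\varphi_e}A_e,\qquad
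Y=\Big(\frac{\bar\ell\,|\cE|}{r|V|\Lambda}\Big)^{1/2}y,\qquad
\int\phi\,d\nu_G=\EE_\ell\,\mathbf E\Big[\frac{\Lambda}{\bar\ell}\,\phi(Y)\Big].
\]
Here $\EE_\ell$ is the average over the lengths in the cell.

\begin{lemma}\label{lem-clt}
One has $\int yy^*d\nu_G=1$ and $\int\|y\|^4d\nu_G\le C(N)$. If first the girth
and then $d$ tend to infinity, $\nu_G$ converges to the standard Gaussian measure
on $\FF^N$, and $X_{\nu_G}\to X_N$ in law.
\end{lemma}

\begin{proof}
Adding $\pi$ to the phase of a spoke preserves $\mathbf P$ and changes the sign of
its amplitude only. So, given their absolute values, the $A_e$ have independent
fair signs. The moment assertions follow from lemma~\ref{lem-spread}, the bound
$\sum A_e^2\le1$, and the upper and lower bounds for the lengths.

Divide the spokes into $\beta N$ classes according to their hub and their flux.
The measure $\mathbf P$ is invariant under permutations of the spokes at each
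vertex. Hence the sum of $A_e^2$ over one class differs from
$(\beta N)^{-1}\sum_{\cS}A_e^2$ by at most $\mathbf E\sum_\cS A_e^4$ in mean
square. Moreover, $\sum_\cS A_e^2\le1$ has the mean $p/(p+d/2)$, which tends to
one. So in our iterated limit each class has the mass $1/(\beta N)$, and
$\max|A_e|\to0$, in probability. By the Lindeberg theorem, $\sqrt N\,y$ becomes
standard Gaussian. Next,
\[
\EE_\ell\mathbf E(\Lambda-\bar\ell)^2\le C\,\mathbf E\sum_{e\in\cE}Q_e^2\to0,
\qquad \frac{|\cE|}{r|V|}\to N .
\]
This proves the convergence of $\nu_G$. The last assertion follows from
lemma~\ref{lem-cont} and \eqref{eq-camp}.
\end{proof}

\begin{prop}\label{prop-poisson}
Fix $N$ and $G$, and choose the lengths in an infinite sequence of cells. For
almost every choice, $\Xi_{\Gamma(N,G,n)}\to X_{\nu_G}$ in law as $n\to\infty$.
\end{prop}

\begin{proof}
We freeze the lengths and use the random phases of lemma~\ref{lem-torus}. Let
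$\zeta_c(k)$ be the function $\zeta(\theta+k\ell)$ of the $c$-th cell. Let
$m_c(k)$ be the $N\times N$ Dirichlet-to-Neumann matrix of this cell at the hubs,
that is, the Schur complement onto the hubs of the sum of its blocks
\eqref{eq-block}. For the whole graph,
\[
\zeta(\theta+k\ell)=\prod_c\zeta_c(k)\cdot\det\sum_cm_c(k).
\]
The $m_c$ are independent stationary Herglotz matrices tending to $ir|V|$ at
$i\infty$. Almost surely the zeros $k_j$ of $\zeta_c$ are simple. By Green's
formula, $m_c$ has there the singular parts $yy^*/\big(\Lambda(k_j-k)\big)$, and it
is regular elsewhere. Thus the spectral process is $Z(P^{(n)},M^{(n)})$, where
\[
M^{(n)}(z)=\frac{\pi}{nr|V|}\sum_{c=1}^nm_c\Big(\frac{\pi z}{\cL}\Big)
\]
and $P^{(n)}$ is the union of the rescaled spectra of the cells. Since
$\cL\sim n|\cE|\bar\ell$, the marks are $(1+o(1))Y$. We check the assumptions of
lemma~\ref{lem-cont}.

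By \eqref{eq-flux} and the law of large numbers, the intensity of $P^{(n)}$
converges to $dx\,d\nu_G$. The marks are bounded, so (ii) holds. The mean number of
zeros of $\zeta_c$ in an interval of length $h$ that have a second zero in this
interval is at most $h\,\omega_c(h)$. Here the $\omega_c$ are uniformly bounded,
depend only on the lengths in the cell, and decrease to zero as $h\downarrow0$,
because the zeros are simple. By the law of large numbers again,
$n^{-1}\sum_c\omega_c(C/n)\to0$. The Poisson limit theorem for superpositions of
independent sparse processes~\cite{DVJ} now gives (i).

Lemma~\ref{lem-mean} gives $\EE m_c=ir|V|$ and $\EE\tr m_c^2=-Nr^2|V|^2$ in the
upper half-plane. Also $\|m_c(i\eta)\|\le C/\eta$ for $\eta\le1$, because $m_c$ is
a Herglotz matrix bounded at $i$. Therefore
\[
\EE\|m_c(i\eta)\|^2=\re\EE\tr m_c(i\eta)^2+2\EE\|\im m_c(i\eta)\|^2
\le\frac C\eta\,\EE\tr\im m_c(i\eta)\le \frac C\eta .
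\]
By independence, $\EE\|M^{(n)}(i\eta)-i\pi\|^2\le Cn^{-2}\cdot n\cdot n/\eta$ for
large $n$, which is (iii).
\end{proof}

\section{Rigidity of the zeros}\label{sec-rig}

From now on we study $X_N$, and the constants do not depend on $N$. The number of
Poisson points in an interval of length $L$ has variance $L$. We show that for
$X_N$ this variance is much smaller, up to the scale $\sqrt N$. We write
$\hat\phi(\omega)=\int\phi(y)e^{-i\omega y}dy$.

\begin{prop}\label{prop-rig}
Let $N\ge3$ and $L=\sqrt N$. If $\phi$ is bounded and integrable and
$|\hat\phi(\omega)|\le\min(L,1/|\omega|)$, then
$\Var\sum_{y\in X_N}\phi(y)\le C\log^2N$.
\end{prop}

\begin{proof}
Give the Poisson points additional independent labels $t$, uniform in $[0,1]$. Let
$\mathcal F_t$ be generated by the points with labels less than $t$. For a square
integrable functional $\Phi$, the covariance identity of Last and
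Penrose~\cite{LP} states that
\begin{equation}\label{eq-lp}
\Var\Phi=\int_0^1dt\int_\RR dx\;\EE\,\big|\EE[D_{x,g,t}\Phi\mid\mathcal F_t,g]\big|^2 .
\end{equation}
Here $D_{x,g,t}\Phi$ is the change of $\Phi$ when the point $(x,g,t)$ is added, and
$g$ is an independent standard Gaussian vector.

Fix $z$ with $\im z=\eta>0$. Let $M_{(t)}$ be the part of $M_N$ coming from the
labels less than $t$, plus $i\pi(1-t)$. Then $\im M_{(t)}\ge\pi(1-t)$.
Lemma~\ref{lem-mean}, applied to the part with labels larger than $t$, shows that
conditioning on $\mathcal F_t$ replaces $M_N(z)$ by $M_{(t)}(z)$ in any bounded
pluriharmonic function of $M_N(z)$. The same holds with $M_{(t')}$, $t'>t$, in
place of $M_N$. In particular, $\EE M_{(t)}^{-1}=-i/\pi$. Put
\[
\sigma_t=g^*M_{(t)}^{-1}g,\qquad v_t=-\im\sigma_t>0,
\]
so that $\EE v_t=N/\pi$ and
\begin{equation}\label{eq-ward}
\|M_{(t)}^{-1}g\|^2,\ \|(M_{(t)}^{-1})^*g\|^2\le\frac{v_t}{\pi(1-t)},\qquad
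\int\frac{dx}{|x-z+\sigma_t|^2}=\frac\pi{\eta+v_t}.
\end{equation}

We first estimate $B=M_{(t)}^{-1}+i/\pi$. By \eqref{eq-ward},
$\EE\|B\|^2\le CN/(1-t)$. Adding a point with label $s<t$ changes $\tr B$ by
$-g^*M_{(t)}^{-2}g/(x-z+\sigma_t)$, and conditioning on $\mathcal F_s$ replaces
$t$ by $s$ in this expression. So \eqref{eq-lp} and \eqref{eq-ward} give
\[
\EE|\tr B|^2\le C\int_0^t\frac{\EE v_s}{(1-s)^2}\,ds\le\frac{CN}{1-t}.
\]
Hence $\EE|g^*Bg|^2\le\EE|\tr B|^2+2\EE\|B\|^2\le CN/(1-t)$. Write
$v_t=\|g\|^2u/\pi$. Then $u$ is a stationary, bounded, positive harmonic function
of $z$, independent of $\|g\|$, and
\begin{equation}\label{eq-u}
\EE u=1,\qquad\EE(u-1)^2\le\frac{C}{N(1-t)} .
\end{equation}

Put $\epsilon_t=\min\{1,1/(N(1-t))\}$. For $\eta\ge1$ we get from \eqref{eq-u}
\begin{equation}\label{eq-inv}
\EE\frac1{\eta+v_t}\le\PP(u<1/2)+\EE\frac{2\pi}{\|g\|^2}\le C\epsilon_t .
\end{equation}
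Next let $\psi(\eta)=\EE\,u\log u$. By stationarity,
$\psi''=\EE\,\Delta(u\log u)=\EE|\nabla u|^2/u$. Thus $\psi$ is convex, and
$0\le\psi\le C/(N(1-t))$ by \eqref{eq-u}. It follows that $\psi$ is non-increasing
and that $\int_\eta^{2\eta}\psi''\le-\psi'(\eta)\le2\psi(\eta/2)/\eta$. Harnack's
inequality $|\nabla u|\le u/\eta$ gives also $\psi''\le\eta^{-2}$. Since
$\EE|\sigma_t'|^2/v_t=N\psi''/\pi$, we obtain
\begin{equation}\label{eq-grad}
\frac1\eta\int_\eta^{2\eta}\EE\frac{|\sigma_t'(is)|^2}{v_t(is)}\,ds\le\frac{CN\epsilon_t}{\eta^2}.
\end{equation}

Now take $\Phi(z)=\sum_{y\in X_N}\eta/|y-z|^2$. Adding the point $(x,g)$
multiplies $\det M_N$ by $-w(z)/(x-z)$, where $w(z)=z-x-g^*M_N(z)^{-1}g$. So it
adds the zeros of the scalar Herglotz function $w$ to $X_N$ and removes its poles.
The argument of $w$ is $\pi$ times the Poisson integral of the indicator of
$\{w<0\}$. Consequently,
\[
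D_{x,g,t}\Phi=-\frac{\partial}{\partial\re z}\arg w(z).
\]
Conditioning on $\mathcal F_t$ replaces $\arg w$ by $\arg(z-x-\sigma_t)$. By
\eqref{eq-lp} and \eqref{eq-ward},
\[
\Var\Phi(z)\le2\pi\int_0^1\EE\,\frac{1+|\sigma_t'|^2}{\eta+v_t}\,dt .
\]
We insert \eqref{eq-inv} and \eqref{eq-grad} and use
$\int\epsilon_t\,dt\le CN^{-1}\log N$. This yields
\begin{equation}\label{eq-varphi}
\frac1\eta\int_\eta^{2\eta}\Var\Phi(is)\,ds\le\frac{C\log N}{\eta^2},\qquad1\le\eta\le L .
\end{equation}

Let $\mu$ be the spectral measure of the stationary process $X_N$, defined by
$\Var\sum\phi(y)=\int|\hat\phi|^2d\mu$, see~\cite{DVJ}. Since
$\Var\Phi(i\eta)=\pi^2\int e^{-2\eta|\omega|}d\mu$, estimate \eqref{eq-varphi}
gives
\[
\mu([-\omega,\omega])\le C\omega^2\log N,\qquad 1/L\le\omega\le1 .
\]
For the high frequencies, average the variance of the number of points in $[0,s]$
over $s\in[0,1]$. This gives
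\[
\int_{|\omega|>1}\omega^{-2}d\mu\le C\,\EE\big(\#X_N\cap[0,1]\big)^2
\le C\int_1^2\EE\,\Phi(is)^2ds\le C\log N .
\]
Summing over dyadic frequencies, we find
$\int\min(L^2,\omega^{-2})\,d\mu\le C\log^2N$.
\end{proof}

\section{Interlacing and the sine process}\label{sec-sine}

Let $x_1<\dots<x_m$, and let the $w_i$ be independent squared moduli of standard
Gaussian variables in $\FF$. The function
\[
F(z)=\sum_i\frac{w_i}{x_i-z}
\]
has exactly one zero $x'_j$ in each interval $(x_j,x_{j+1})$. The passage from $x$
to $x'$ is called an \emph{interlacing step}. The $x'_j$ are the eigenvalues of the
compression of $\mathrm{diag}(x)$ to the orthogonal complement of a Gaussian
vector. By rotation invariance, the result $x^{(k)}$ of $k$ independent steps is
distributed as the spectrum of the compression to the orthogonal complement of $k$
Gaussian vectors. By Jacobi's identity for complementary minors, this spectrum is
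\begin{equation}\label{eq-fin}
Z\Big(x,\ \sum_i\frac{h_ih_i^*}{x_i-z}\Big),
\end{equation}
where the $h_i$ are independent standard Gaussian vectors in $\FF^k$.

We put
\[
L=N^{1/2},\qquad T=\lfloor N^{1/20}\rfloor,\qquad\epsilon=1/200 .
\]
Let $\tilde x$ be the spectrum of an $N\times N$ GOE or GUE matrix, according to
$\beta$, independent of $M_{N+T}$. We scale it so that the semicircle density is
$\varrho(E)=\big(1-(\pi E/2N)^2\big)_+^{1/2}$. Then $\tilde x^{(k)}$ is distributed
as the spectrum of a principal submatrix of size $N-k$. Two known facts are needed.
\begin{itemize}
\item[(A)] With probability tending to one,
$\big|\#\{i:\tilde x_i\le E\}-\int_{-\infty}^E\varrho\big|\le N^\epsilon$ for all
$E$, see~\cite{EYY}.
\item[(B)] Uniformly in $k\le T$ and $|E|\le L$, the configuration
$\tilde x^{(k)}-E$ converges in law to $\Sine_\beta$. Its one- and two-point
functions are locally uniformly bounded. See~\cite{Me}.
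\end{itemize}

We graft a piece of $X_N$ into $\tilde x$. Let $y_1<\dots<y_m$ be the points of
$X_N$ in $[-L,L]$. Remove from $\tilde x$ the $m$ points closest to the origin,
insert the $y_i$, and call the ordered result $x$. Put
$q(E)=\#\{i:y_i\le E\}-(E+L)$. Let $\cG$ be the event on which the bound in (A)
holds and
\[
|q(L)|\le N^\epsilon,\qquad\int_{-L}^Lq(E)^2dE\le LN^{2\epsilon}.
\]
By proposition~\ref{prop-rig}, $\PP(\cG)\to1$.

Integrating along the graph of the counting function of the $y_i$, one finds
\[
\int_0^m\big(t-y_{\lceil t\rceil}-L\big)^2dt=\int_{-L}^Lq(E)^2dE+\frac13\,q(L)^3 .
\]
On $\cG$ this gives $\sum_i(y_i+L-i)^2\le CLN^{2\epsilon}$. By (A), the $i$-th
removed point is $i-L+O(N^\epsilon)$. Ordering two sequences does not increase
their Euclidean distance. Hence, for large $N$,
\begin{equation}\label{eq-l2}
\|x-\tilde x\|^2\le LN^{1/50}\quad\text{on }\cG .
\end{equation}

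For a non-negative $f\in C^1_c(\RR)$ and a configuration $X$, put
$\Psi(X,E)=\exp\big(-\sum_{y\in X}f(y-E)\big)$. The expectations of $\Psi(X,0)$
for all such $f$ determine convergence in law.

\begin{lemma}\label{lem-graft}
Uniformly in $k\le T$ and $|E|\le L/4$, one has
$\EE\Psi(x^{(k)},E)=\EE\Psi(X_{N+k},0)+o(1)$.
\end{lemma}

\begin{proof}
We realize $x^{(k)}$ by \eqref{eq-fin} and denote the matrix there by
$\tilde M_k$. At the points $y_i$ we use the first $k$ components of the vectors of
lemma~\ref{lem-schur}, and at the other points we use new independent vectors.
Then $\hat M_k$ and $\tilde M_k$ contain the same sum over the $y_i$. Let $R$ and
$\tilde R$ be the remaining parts. We claim that, for $|E|\le L/2$ and
$\lambda=\log\frac{L+E}{L-E}$,
\begin{equation}\label{eq-far}
\EE\,1_\cG\big(\|R(E)-\lambda\|^2+\|\tilde R(E)-\lambda\|^2\big)\le CT^2/L .
\end{equation}

By \eqref{eq-hat}, $R(E)$ is the limit of $i\pi+\sum_yh_yh_y^*\phi_\rho(y)$, where
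\[
\phi_\rho(y)=1_{|y|>L}\Big(\frac1{y-E}-\frac1{y-i\rho}\Big).
\]
The mean $i\pi+\int\phi_\rho$ tends to $\lambda$. Replacing $h_yh_y^*$ by the
identity costs at most $CT^2\int|\phi_\rho|^2\le CT^2/L$ in mean square. The
function $\phi_\rho$ has total variation $O(1/L)$, and it differs from
$1_{L<|y|<\rho}/y$ by a function of bounded $L^1$ norm. Therefore
$|\hat\phi_\rho(\omega)|\le CL^{-1}\min(L,1/|\omega|)$. By
proposition~\ref{prop-rig}, $\sum_y\phi_\rho(y)$ has variance
$O(L^{-2}\log^2N)$. Fatou's lemma gives the bound for $R$.

For $\tilde R$, the replacement of $h_ih_i^*$ by the identity again costs $CT^2/L$.
On $\cG$, summation by parts and (A) show that the remaining scalar sum equals
\[
\int_{|y|>L}\frac{\varrho(y)\,dy}{y-E}+O(N^\epsilon/L)=\lambda+O(N^\epsilon/L).
\]
Here we used that the principal value integral over the whole line is
$-\pi^2E/(2N)$ and that $\varrho=1+O(1/N)$ on $[-L,L]$. This proves
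\eqref{eq-far}.

Take $\delta=N^{-1/10}$. If $\|\hat M_k(E)-\tilde M_k(E)\|\le\delta$, the values of
$n_-$ for these two matrices differ at most by the number of eigenvalues of
$\hat M_k(E)$ in $[-\delta,\delta]$. By \eqref{eq-weg} the mean of this number is
at most $CT\delta$. Together with \eqref{eq-far}, this gives
\[
\EE\,1_\cG\big|n_-(\hat M_k(E))-n_-(\tilde M_k(E))\big|
\le CT\delta+\frac{CT^3}{L\delta^2}\le CN^{-1/20}.
\]
On $\cG$ the two matrices have the same poles in $[-L/2,L/2]$. The assertion
follows from \eqref{eq-count} and the stationarity of $X_{N+k}$.
\end{proof}

We now run the interlacing steps for $x$ and $\tilde x$ with the same weights. Put
$u^{(k)}=x^{(k)}-\tilde x^{(k)}$. Let $J_k$ be the set of labels $j$ with
$|\tilde x_j^{(k)}|\le L/2$.

\begin{lemma}\label{lem-couple}
There is a set of $T-o(T)$ values $k<T$ on which, uniformly,
\begin{equation}\label{eq-gaps}
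\EE\,1_\cG\sum_{j\in J_k}\min\big(1,|u^{(k)}_{j+1}-u^{(k)}_j|\big)=o(L).
\end{equation}
\end{lemma}

\begin{proof}
Consider the step from $k$ to $k+1$. We drop the index $k$ and mark the result of
the step by a prime. For $s\in[0,1]$ let $x^s=\tilde x+su$, let $F_s$ be the
function $F$ of this configuration, and let $z_j$ be its zero in
$(x_j^s,x^s_{j+1})$. Implicit differentiation gives $u'=Ku$, where
\[
K=\int_0^1K^s\,ds,\qquad K^s_{ji}=\frac{w_i}{(x^s_i-z_j)^2F_s'(z_j)} .
\]
The rows of $K^s$ have sum one. The vectors $\big(\sqrt{w_i}/(x_i^s-z_j)\big)_i$
are orthogonal for different $j$, so the columns have sums at most one. It follows
that
\begin{equation}\label{eq-diss}
\|u\|^2-\|u'\|^2\ge\sum_{j,i}K_{ji}(u_i-u'_j)^2
\ge\frac12\sum_j\min(K_{jj},K_{j,j+1})\,(u_{j+1}-u_j)^2 .
\end{equation}
Denote the last expression by $\mathcal D_k$. By \eqref{eq-l2},
$\sum_{k<T}\EE\,1_\cG\mathcal D_k\le LN^{1/50}$. So, for all $k<T$ with at most
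$N^{1/25}=o(T)$ exceptions,
\begin{equation}\label{eq-goodk}
\EE\,1_\cG\mathcal D_k\le LN^{-1/50}.
\end{equation}
Also $|u_i|\le L^{2/3}$ on $\cG$ at every step.

It remains to bound $K_{jj}$ and $K_{j,j+1}$ from below for most $j$. Fix a small
$\delta>0$ and $s\in[0,1/2]$. Put $\gamma_j=x^s_{j+1}-x^s_j$. We call $j\in J_k$
\emph{good} if
\[
\delta\le\gamma_j\le1/\delta,\qquad w_j,w_{j+1}\ge\delta,\qquad|F_s(x^s_j+i)|\le\delta^{-4}.
\]

We claim that on $\cG$ the mean number of labels that are not good is at most
$C\sqrt\delta\,L$. The gap $\gamma_j$ is at least half of the corresponding gap of
$\tilde x$. So by (B) the mean number of $j$ with $\gamma_j<\delta$ is at most
$C\delta L$. There are at most $C\delta L$ gaps longer than $1/\delta$, and
$\PP(w_j<\delta)\le C\sqrt\delta$.

For the last condition, note that the counting function of $x^s$ differs from that
of $\varrho$ by $O(L^{2/3})$, by (A) and interlacing. The weights are independent
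of $x^s$ and $\cG$, so $\EE\,1_\cG|F_s(iL)|\le C$. The positive harmonic function
$\re(-iF_s)^{1/2}$ is comparable to $|F_s|^{1/2}$. Harnack's inequality and the
Poisson formula in the half-plane $\im z>1$ therefore give
\[
\sum_{j\in J_k:\,\gamma_j\ge\delta}|F_s(x_j^s+i)|^{1/2}
\le\frac C\delta\int_{-L}^L|F_s(E+i)|^{1/2}dE\le\frac{CL}\delta\,|F_s(iL)|^{1/2}.
\]
On average at most $C\delta L$ terms of this sum exceed $\delta^{-2}$. This proves
the claim.

Let $j$ be good; the constants in this paragraph depend on $\delta$. Suppose that
a point $y$ of the $j$-th gap is at a distance at least $c$ from both its ends. Then
$|x_l^s-x_j^s-i|\le C|x_l^s-y|$ for all $l$, and hence
\begin{equation}\label{eq-mid}
F_s'(y)+|F_s(y)-F_s(x_j^s+i)|\le C\im F_s(x_j^s+i)\le C .
\end{equation}
In particular $|F_s(y_0)|\le C$ at the midpoint $y_0$. All terms of $F_s$ increase
in the gap. If $z_j>y_0$, it follows that
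\[
C\ge F_s(z_j)-F_s(y_0)\ge w_{j+1}\Big(\frac1{x^s_{j+1}-z_j}-\frac2{\gamma_j}\Big).
\]
The case $z_j<y_0$ is symmetric. So $z_j$ stays away from both ends of the gap, and
\eqref{eq-mid} gives $F_s'(z_j)\le C$. Therefore
$K^s_{jj},K^s_{j,j+1}\ge\delta^3/F_s'(z_j)\ge c(\delta)$.

By the claim, all labels except $C\sqrt\delta\,L$ on average are good for at least
half of the values $s\in[0,1/2]$. For these labels
$\min(K_{jj},K_{j,j+1})\ge c(\delta)/4$. With \eqref{eq-goodk} and the
Cauchy--Schwarz inequality, the left-hand side of \eqref{eq-gaps} is at most
$C\sqrt\delta\,L+C(\delta)LN^{-1/100}$. We let $N\to\infty$ and then
$\delta\to0$.
\end{proof}

\begin{prop}\label{prop-sine}
There is a set $\mathcal N$ of positive integers of density one such that
$X_N\to\Sine_\beta$ in law as $N\to\infty$ in $\mathcal N$.
\end{prop}

\begin{proof}
For each $N$ choose any $k$ from the set of lemma~\ref{lem-couple}. We show that
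$X_{N+k}\to\Sine_\beta$. We work on $\cG$ and omit the index $k$ of the
configurations. Let $\chi$ be the increasing piecewise linear function with
$\chi(\tilde x_j)=x_j$. Put $I=[-L/4,L/4]$ and $I'=[-L/3,L/3]$. On $I'$ one has
$|\chi(E)-E|\le L^{2/3}$. For any $R\ge1$,
\[
\int_{I'}(1-\chi')_+\le R\sum_{j\in J_k}\min\big(1,|u_{j+1}-u_j|\big)+|I'_R|,
\]
where $I'_R$ is the part of $I'$ covered by gaps of $\tilde x$ longer than $R$. By
(B), $\limsup_N\EE|I_R'|/L\to0$ as $R\to\infty$. Moreover,
$\int_{I'}(\chi'-1)=O(L^{2/3})$. So lemma~\ref{lem-couple} yields
\begin{equation}\label{eq-chi}
\int_{I'}|\chi'-1|=o(L)\quad\text{in probability}.
\end{equation}

Let $f$ be supported in $[-a,a]$, and put
$\omega(E)=\int_{|y-E|\le a+1}|\chi'(y)-1|\,dy$. If $\omega(E)<1$, then
\[
\big|\Psi(x,\chi(E))-\Psi(\tilde x,E)\big|
\le\sup|f'|\;\omega(E)\;\#\{j:|\tilde x_j-E|\le a+1\}.
\]
For $E$ uniform in $I$, the variable $\omega(E)$ tends to zero in probability by
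\eqref{eq-chi}, and the last factor has bounded mean by (B). Changing variables
and using \eqref{eq-chi} once more, we get
\[
\EE\int_I\Psi(x,E)\,dE=\EE\int_I\Psi(x,\chi(E))\,dE+o(L)
=\EE\int_I\Psi(\tilde x,E)\,dE+o(L).
\]
Divide by $|I|$. By lemma~\ref{lem-graft} and (B), we obtain
$\EE\Psi(X_{N+k},0)\to\EE\Psi(\Sine_\beta,0)$, as required.

Thus $T^{-1}\sum_{k<T}\dist(X_{N+k},\Sine_\beta)\to0$. Dividing the integers into
consecutive blocks of the form $[N,N+T)$, we see that the sequence
$\dist(X_N,\Sine_\beta)$ tends to zero in the sense of Ces\`aro. Hence it tends to
zero along a set of density one.
\end{proof}

\section{Relationship between the spectra of quantum graphs and random matrices}\label{sec-main}

We can now state the main result. Recall that $\Xi_\Gamma$ describes a single
operator: the lengths are fixed, and the only average is over the energy. Recall
also that $d$-regular graphs of arbitrarily large girth exist for every $d$.

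\begin{theorem}\label{thmain}
Let $\beta\in\{1,2\}$. Let the edge lengths be independent, with a common
non-atomic distribution supported by a compact subinterval of $(0,\infty)$, and let
the potentials on the edges be arbitrary bounded real functions.

\textup{(A)} Let $\varepsilon>0$. Let $N\in\mathcal N$ be large enough, let
$d\ge d_0(N,\varepsilon)$, and let $G$ be any $d$-regular graph of girth at least
$g_0(N,d,\varepsilon)$. Then, almost surely, for all large $n$,
\[
\dist\big(\Xi_{\Gamma(N,G,n)},\Sine_\beta\big)<\varepsilon .
\]

\textup{(B)} There is a non-random sequence of finite connected graphs $\Gamma_j$
with Kirchhoff conditions such that, for almost every choice of the lengths,
$\Xi_{\Gamma_j}\to\Sine_\beta$ in law. For $\beta=1$ these graphs carry no
magnetic field, and for $\beta=2$ all fluxes are $0$ or $\pi/2$.
\end{theorem}

\begin{proof}
(A) By proposition~\ref{prop-sine}, $\dist(X_N,\Sine_\beta)<\varepsilon/3$ for
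large $N\in\mathcal N$. By lemma~\ref{lem-clt}, $\dist(X_{\nu_G},X_N)<\varepsilon/3$
if $d$ and then the girth are large. By proposition~\ref{prop-poisson}, almost
surely $\dist(\Xi_{\Gamma(N,G,n)},X_{\nu_G})<\varepsilon/3$ for large $n$.

(B) Apply (A) with $\varepsilon=1/j$, and take $n$ so large that the inequality
fails with probability less than $2^{-j}$. The Borel--Cantelli lemma completes the
proof.
\end{proof}

\section{Level spacings}

The quantity measured in the experiments of~\cite{KS} is the distribution of the
distances between neighbouring eigenvalues. Its limit is determined by
theorem~\ref{thmain}.

\begin{prop}
For almost every choice of the lengths, the empirical distribution of the first
$m$ spacings $\xi_{i+1}-\xi_i$ of the graph $\Gamma_j$ has a weak limit $\mu_j$ as
$m\to\infty$. As $j\to\infty$, the measures $\mu_j$ converge weakly to the
Gaudin--Mehta spacing distribution of the GOE for $\beta=1$, and of the GUE for
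$\beta=2$.
\end{prop}

\begin{proof}
A stationary process almost surely has no point at a given place, so the
probability that an interval is empty passes to all our limits. Since
$\xi_m/m\to1$, we have for $s>0$
\[
\lim_{m\to\infty}\frac1m\sum_{i\le m}(\xi_{i+1}-\xi_i-s)_+
=\PP\big(\Xi_{\Gamma_j}\cap(0,s]=\emptyset\big).
\]
The functions of $s$ on the left are convex, and their second derivatives are the
empirical spacing distributions on $(0,\infty)$. These distributions have bounded
means and are therefore tight. Convergence of convex functions implies weak
convergence of their second derivatives, so $\mu_j$ exists. By
theorem~\ref{thmain}, the right-hand side converges to the corresponding
probability for $\Sine_\beta$, whose second derivative is the Gaudin--Mehta
density~\cite{Me}. The same argument then gives the convergence of $\mu_j$.
\end{proof}

\begin{rem}
The absence of atoms in the distribution of the lengths was used only to apply
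lemma~\ref{lem-torus}. The rest of the proof concerns the zeros of
$\zeta(\theta+\pi z\ell/\cL)$ with uniform phases, and it remains valid when all
lengths are equal to one. The law of these zeros is continuous in $\ell$. Hence
there are graphs $\Gamma_j$ and numbers $\varepsilon_j>0$ such that
$\Xi_{\Gamma_j}\to\Sine_\beta$ for \emph{every} choice of rationally independent
lengths in $[1,1+\varepsilon_j]$. For exactly equal lengths and no potential, the
numbers $k_j$ form a periodic set, in accordance with~\cite{P}. So an arbitrarily
small change of the lengths turns this periodic pattern into a spectrum with
approximately random matrix statistics.
\end{rem}

\begin{rem}
The parameters of $\Gamma_j$ are chosen one after another, and the proof gives no
rates for them. The hubs are essential: they turn the weak spreading of the
eigenfunctions in lemma~\ref{lem-spread} into Gaussian residues. The prediction of
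Kottos and Smilansky for graphs of bounded degree, and for complete graphs, is not
covered by this argument.
\end{rem}

\end{document}
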